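\documentclass[10pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm,a4wide}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\su}{\mathfrak{su}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\den}[1]{[\![#1]\!]}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\cone}{cone}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Example}[Theorem]{Example}

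\title{Boundary Terms at Infinity and the Values of the\\ Supersymmetric Yang--Mills Integrals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We evaluate the supersymmetric Yang--Mills integrals in dimensions $D=4,6,10$ for every compact semisimple Lie algebra. For $\su(N)$ the normalized values are $N^{-2}$ if $D=4,6$, and $\sum_{k\mid N}k^{-2}$ if $D=10$. This proves the formula for the partition function of the IKKT matrix model that was conjectured by Green and Gutperle and derived formally by Moore, Nekrasov and Shatashvili. The integrals are the bulk terms in the Witten index of a non-Fredholm Dirac--Schr\"odinger operator. We compute them from a flux through large spheres, as in the trace formulas of Callias and F\"urst.
\end{abstract}

\section{Introduction}

The aim of this paper is to find the value of the supersymmetric Yang--Mills integral
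\begin{align}\label{defZ}
\cZ_D(\g):=\frac{(2\pi)^{-\frac{(D-1)n}{2}}}{\vol G}\int_{\g^D}\Pf\Big(\sum_{\mu=1}^{D}\ad X_\mu\otimes\Gamma^\mu\Big)\exp\Big(-\frac12\sum_{\mu<\nu}\big|[X_\mu,X_\nu]\big|^2\Big)\dd X
\end{align}
for $D\in\{4,6,10\}$. For $D=10$ and $\g=\su(N)$ this is the partition function of the IKKT matrix model \cite{IKKT}.

We first explain the symbols in (\ref{defZ}). The Lie algebra $\g$ is compact and semisimple, of dimension $n$ and rank $r$, and $G$ is its adjoint group. All norms and volumes refer to a fixed invariant inner product $(\cdot,\cdot)$. The $\Gamma^\mu$ are the Weyl matrices of the model. They are complex symmetric matrices of size $2D-4$ with
\begin{align}\label{weyl}
\Gamma^\mu\overline{\Gamma^\nu}+\Gamma^\nu\overline{\Gamma^\mu}=2\delta_{\mu\nu},
\end{align}
and we use the realization (\ref{gamma}) below. Reversing the orientation of $\R^{2D-4}$ multiplies the Pfaffian by $(-1)^n$, and we take the orientation for which $\cZ_D(\su(2))>0$. We set $\cZ_D(0):=1$.

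Let $\ft\subset\g$ be a Cartan subalgebra, with torus $T$, roots $\Delta$, positive roots $\Delta^+$, root lattice $Q$ and Weyl group $W$. We identify $\ft^*$ with $\ft$. A \emph{basis} is any set $B$ of $r$ linearly independent roots, and $\cone B$ is the set of their non-negative combinations. A \emph{wall} is a hyperplane in $\ft$ spanned by roots. Define
\begin{align}\label{defN}
\mathcal N(\xi):=\sum_{\substack{B\subseteq\Delta^+\text{ basis}\\ \xi\in\cone B}}\frac{1}{[Q:\Z B]},\qquad \xi\in\ft.
\end{align}
Our main result reduces the four-dimensional integral to this finite sum.

\begin{Theorem}[Theorem \ref{main}]\label{intro1}
For any $\xi\in\ft$ which lies on no wall,
\begin{align*}
\cZ_4(\g)=\frac{1}{|W|^2}\sum_{w\in W}\mathcal N(w\xi).
\end{align*}
\end{Theorem}

The other two dimensions are expressed through $\cZ_4$. For a homomorphism $\rho:\su(2)\to\g$, possibly zero, let $C_\rho\subseteq G$ be the centralizer of its image. Write $C_\rho^0$ for the identity component and $\fc_\rho$ for the Lie algebra of $C_\rho$.

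\begin{Theorem}[Theorem \ref{main2}]\label{intro2}
We have $\cZ_6(\g)=\cZ_4(\g)$, and
\begin{align}\label{ten}
\cZ_{10}(\g)=\sum_{\rho}\frac{\cZ_4(\fc_\rho)}{|C_\rho/C_\rho^0|\cdot|\operatorname{centre}(C_\rho^0)|},
\end{align}
where $\rho$ runs through the conjugacy classes of homomorphisms for which $\fc_\rho$ is semisimple or zero.
\end{Theorem}

In particular all the integrals are positive rational numbers. For the unitary groups both sums can be carried out.

\begin{Corollary}[Corollary \ref{sun}]\label{intro3}
For all $N\geq2$,
\begin{align*}
\cZ_4(\su(N))=\cZ_6(\su(N))=\frac1{N^2},\qquad \cZ_{10}(\su(N))=\sum_{k\mid N}\frac1{k^2}.
\end{align*}
\end{Corollary}

The problem arises in index theory. The supercharge of Yang--Mills quantum mechanics is a Dirac--Schr\"odinger operator on $\g^{D-1}$. Its potential vanishes on the cone of commuting tuples, and it is not Fredholm. The integral (\ref{defZ}) appears in the short-time, or bulk, term of its Witten index, and the Pfaffian is what remains of the trace over the Clifford module \cite{Yi,SS}. This serves only as motivation, and all our arguments are finite dimensional.

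F\"urst \cite{F} extended the trace formula of Callias \cite{Cal} to operator potentials which need not be invertible at infinity. His proof has three steps. The partial trace over the Clifford factor removes the non-summable terms, the remainder is written as a divergence, and the flux through a large sphere is computed with the potential frozen. The theorems of \cite{F} do not apply to a quadratically growing potential, but these three steps have analogues in our proof, with a Berezin integral in the role of the partial trace. We couple (\ref{defZ}) to a flag manifold through a parameter $t$. The resulting integral is a multiple of $\cZ_4(\g)$ at $t=0$ and vanishes at $t=\infty$, and its derivative is a flux at infinity. As in \cite{F}, the frozen problem is itself degenerate. Here it contains the same integral for an algebra of rank $r-1$, so the flux formula becomes a recursion (Proposition \ref{flux}), which we solve.

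We close the introduction with the history of the problem. The case $\su(2)$ was computed by Yi \cite{Yi} and by Sethi and Stern \cite{SS}. Green and Gutperle \cite{GG} conjectured the value of $\cZ_{10}(\su(N))$. Krauth, Nicolai and Staudacher \cite{KNS} formulated the conjecture for the smaller dimensions and tested it numerically. Moore, Nekrasov and Shatashvili \cite{MNS} obtained the values in Corollary \ref{intro3} by a formal deformation. They treat a complex matrix and its adjoint as independent variables, do not control the terms at infinity, and arrive at a divergent integral over $\ft$, which is then defined by a contour prescription. Austing \cite{Aus} discusses the difficulties of this argument. Absolute convergence of (\ref{defZ}) was proved by Austing and Wheater \cite{AW}.

For other groups the contour prescription was evaluated in \cite{KS,St,Pe,Fi,Ea}. Staudacher \cite{St} observed that the outcome differs from the prediction of Kac and Smilga \cite{KaS}, and Hwang and Yi \cite{HY} gave a physical explanation of the difference. The recent preprint \cite{OAI} proves that the $SU(N)$ supercharge for $D=10$ has a one-dimensional kernel. That is a different quantity, since the index and the bulk term differ by a contribution of the continuous spectrum. To our knowledge, (\ref{defZ}) has not been evaluated rigorously for any simple Lie algebra of rank greater than one.

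Several of our tools are borrowed. The description of the integrand by Mathai--Quillen forms \cite{MQ} is that of \cite{MNS}. The estimates in Section \ref{secint} are a version of the power counting in \cite{AW} which is stable under deformation. The mass deformation in Section \ref{secmass} goes back to Vafa and Witten \cite{VW}, and was applied to this problem without estimates in \cite{PR,MNS,KaS}. The auxiliary flag manifold is in the spirit of the framed objects of Joyce and Song \cite{JS}, and wall-crossing smoothed by error functions is known in gauged quantum mechanics \cite{HKY}.

\section{Integrability properties of the Pfaffian}\label{secint}

In this section we fix the Weyl matrices and prove the estimate on which all later limits rest. We write $\jp{a}:=(1+|a|^2)^{1/2}$, and for a tuple $X\in\g^k$,
\begin{align*}
c(X)^2:=\sum_{\mu<\nu}\big|[X_\mu,X_\nu]\big|^2.
\end{align*}
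We have $\g=\ft\oplus\bigoplus_{\alpha\in\Delta^+}\g_\alpha$, where $h\in\ft$ acts on the plane $\g_\alpha$ as $\alpha(h)$ times a rotation by $\pi/2$. The $\g_\alpha$-component of $u$ is $u^\alpha$. For $x\in\ft^k$ we regard $\alpha(x)$ as a vector in $\R^k$.

Put $q:=(D-4)/2\in\{0,1,3\}$, and regard $K:=\C^{1+q}$ as a Euclidean space of dimension $D-2$. Define an alternating real bilinear map $b:K\times K\to\R\oplus\C^q$ by
\begin{align*}
b(y,y'):=\Big(-\operatorname{Im}\sum_{a=0}^q\overline{y_a}y'_a,\ \big(y_0y'_a-y_ay'_0+\overline{y_{a+1}y'_{a+2}-y_{a+2}y'_{a+1}}\big)_{a=1}^q\Big).
\end{align*}
The long conjugated term is present only for $q=3$, and its indices are cyclic in $\{1,2,3\}$. Let $L_yy':=((y,y'),b(y,y'))$, so that $L_y$ is a real square matrix. For $x=(x_1,x_2,y)\in\R^2\oplus K$ and $\phi=x_1+ix_2$ set
\begin{align}\label{gamma}
\Gamma(x)=\sum_\mu x_\mu\Gamma^\mu:=\begin{pmatrix}\bar\phi&L_y^{\mathsf T}\\ L_y&-\phi\end{pmatrix}.
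\end{align}

\begin{Lemma}\label{algebra}
The matrices (\ref{gamma}) satisfy (\ref{weyl}). If $(e_i)$ is an orthonormal basis of $K$ and $y=\sum y_i\otimes e_i\in\g\otimes K$, then $\sigma(y):=\sum_{i<j}[y_i,y_j]\otimes b(e_i,e_j)$ has norm $c(y)$.
\end{Lemma}

\begin{proof}
The Lagrange identity and the Pl\"ucker relation give $|b(y,y')|^2=|y|^2|y'|^2-(y,y')^2$. Thus $L_y^{\mathsf T}L_y=|y|^2$, which implies (\ref{weyl}). The quadratic form $|b(\omega)|^2-|\omega|^2$ on $\Lambda^2K$ vanishes on decomposable vectors, so it is a linear function of $\omega\wedge\omega$. For $\omega=\sum_{i<j}[y_i,y_j]\otimes e_i\wedge e_j$, the square $\omega\wedge\omega$, contracted with the inner product of $\g$, is zero by the Jacobi identity.
\end{proof}

For a commuting tuple $x$ and any tuple $u$, the root decomposition gives
\begin{align}\label{lagrange}
\sum_{\mu<\nu}\big|[x_\mu,u_\nu]-[x_\nu,u_\mu]\big|^2+\Big|\sum_\mu[x_\mu,u_\mu]\Big|^2=\sum_{\mu,\nu}\big|[x_\mu,u_\nu]\big|^2.
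\end{align}

\begin{Lemma}\label{near}
Let $\g$ be any compact Lie algebra, and let $k\geq2$. There is a constant $C$ such that each $X\in\g^k$ is conjugate to some $x+u$ with $x\in\ft^k$, $u\perp\ft^k$, and
\begin{align*}
|u|^2\leq Cc(X),\qquad |\alpha(x)|\,|u^\alpha|\leq Cc(X),\quad\alpha\in\Delta^+.
\end{align*}
\end{Lemma}

\begin{proof}
Let $d(X)$ be the distance from $X$ to the commuting tuples. We show $d(X)^2\leq Cc(X)$ by induction on $\dim\g$. The centre splits off, so let $\g$ be semisimple. By homogeneity and compactness it suffices to work near a commuting tuple $z$ with $|z|=1$. Its centralizer $\fl$ is a proper subalgebra. By the slice theorem, $X$ is conjugate to $X'+u$, where $X'\in\fl^k$ is near $z$, $u\in(\fl^\perp)^k$ is small, and $\sum[z_\mu,u_\mu]=0$. The $\fl^\perp$-components of the commutators are $[z_\mu,u_\nu]-[z_\nu,u_\mu]+o(|u|)$. Hence $|u|\leq Cc(X)$ by (\ref{lagrange}), and $c(X')\leq c(X)+C|u|^2\leq Cc(X)$. The induction hypothesis for $X'$ gives the claim.

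Now conjugate $X$ so that a nearest commuting tuple $x$ lies in $\ft^k$. Then $u=X-x$ is orthogonal to $\ft^k$ and to the orbit of $x$, so $\sum[x_\mu,u_\mu]=0$. By (\ref{lagrange}), $|\alpha(x)||u^\alpha|\leq c(X)+C|u|^2$.
\end{proof}

All our integrands contain a factor $e^{-S}$ with $S\geq0$, and we estimate them on the sets $\{S\leq s\}$, $s\geq1$. We write $A\lesssim A'$ if $A\leq Cs^CA'$ with a constant $C$ which is independent of $s$ and of the deformation parameters. Powers of $s$ do no harm, because
\begin{align}\label{layers}
\int|f|e^{-S}\leq\sum_{s=1}^\infty e^{1-s}\int_{\{S\leq s\}}|f|.
\end{align}

\begin{Definition}\label{cell}
For $x\in\ft^D$ let $M_x$ be the operator on $\g$ which is $1$ on $\ft$ and $\jp{\alpha(x)}$ on $\g_\alpha$. The \emph{cell} of $x$ is the set of all conjugates of tuples $x+u$ with $|M_xu|\lesssim1$.
\end{Definition}

By Lemma \ref{near}, the set where $c(X)\lesssim1$ is covered by the cells of the points of a fixed lattice in $\ft^D$. On the cell of $x$ we have $\jp{X}\lesssim\jp{x}\lesssim\jp{X}$.

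\begin{Lemma}\label{volume}
The cell of $x$ has volume $\lesssim(\det M_x)^{2-D}$.
\end{Lemma}

\begin{proof}
Write $M=M_x$. From $\jp{a+a'}\leq2\jp{a}\jp{a'}$ we get $|M[\xi,\eta]|\leq C|M\xi||M\eta|$. The cell is $G\mathcal A$, where $\mathcal A=\{x+u:|Mu|\lesssim1\}$ is invariant under $T$. If $|M^2\xi|\leq1$, then $|M[\xi,x]|\leq C$. The exponential series therefore shows that
\begin{align*}
U:=\{\exp\xi:\ \xi\perp\ft,\ |M^2\xi|\leq1\}\cdot T
\end{align*}
maps $\mathcal A$ into a set $\mathcal A'$ of the same form. The normalized Haar measure $|U|$ is at least $C^{-1}(\det M)^{-2}$. For each $X\in G\mathcal A$, the set of $g$ with $gX\in\mathcal A'$ contains a translate of $U$. By Fubini's theorem, $|U|\vol(G\mathcal A)\leq\vol\mathcal A'\lesssim(\det M)^{-D}$.
\end{proof}

Let $\Psi$ be a vector of anticommuting variables in $\g\otimes\R^{2D-4}$. The Pfaffian in (\ref{defZ}) is the top coefficient of $e^{\Theta_0}$, where
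\begin{align*}
\Theta_0:=\frac12\sum_\mu\big((\ad X_\mu\otimes\Gamma^\mu)\Psi,\Psi\big).
\end{align*}
We estimate such coefficients by rescaling. Assign a positive \emph{weight} to each odd variable. The \emph{size} of a polynomial is the largest modulus of its coefficients after each variable has been multiplied by its weight. If $\Theta$ has no constant term and has size $\lesssim1$, and $\Xi$ has size $\lesssim\lambda$, then the top coefficient of $\Xi e^\Theta$ is $\lesssim\lambda$ divided by the product of all weights.

\begin{Definition}\label{weights}
Given $x\in\ft^D$, choose $\beta_1,\dots,\beta_r$ successively, so that $\beta_j$ minimizes $\jp{\beta(x)}$ among the roots outside the span of $\beta_1,\dots,\beta_{j-1}$. Put $R_j:=\jp{\beta_j(x)}$, and let $(h_j)$ be the dual basis of $\ft$. The odd variables along $h_j$ get the weight $R_j^{3/2}$, and those along $\g_\alpha$ get the weight $\jp{\alpha(x)}^{-1/2}$.
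\end{Definition}

By construction,
\begin{align}\label{greedy}
\alpha(h_j)\neq0\quad\Longrightarrow\quad\jp{\alpha(x)}\geq R_j.
\end{align}

\begin{Proposition}\label{power}
If $X=x+u$ with $|M_xu|\lesssim1$, then $\Theta_0$ has size $\lesssim1$. The integral of the modulus of the Pfaffian over the cell of $x$ is $\lesssim\prod_jR_j^{-3(D-2)}$. In particular (\ref{defZ}) converges absolutely.
\end{Proposition}

\begin{proof}
The matrix $\ad X_\mu$ has no entries between $\ft$ and $\ft$. Its entries between $h_j$ and $\g_\alpha$ are at most $|\alpha(h_j)||u^\alpha|$. After rescaling they are $\lesssim|\alpha(h_j)|R_j^{3/2}\jp{\alpha(x)}^{-3/2}\lesssim1$, by (\ref{greedy}). On $\ft^\perp$, the operator $\ad x_\mu$ preserves each $\g_\alpha$ and has norm at most $\jp{\alpha(x)}$ there, while $|u|\lesssim1$. This proves the first claim.

The reciprocal of the product of the weights is $(\det M_x)^{D-2}\prod_jR_j^{-3(D-2)}$, so the second claim follows from Lemma \ref{volume}. The sum over all lattice points is bounded by a multiple of $\sum_B\int\prod_{\beta\in B}\jp{\beta(x)}^{-3(D-2)}\dd x$, where $B$ runs through the bases. In the coordinates $\beta(x)\in\R^D$, $\beta\in B$, each integral factorizes, and it is finite because $3(D-2)>D$.
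\end{proof}

\section{Construction of the deformed densities}\label{secforms}

We now place the integrand of (\ref{defZ}) in a class of densities whose variations are divergences.

A \emph{datum} consists of a complex $G$-manifold $Y$ with an invariant, possibly degenerate, Riemannian metric, a Hermitian $G$-bundle $E\to Y$ with an invariant unitary connection $\nabla$, and an invariant section $\sigma=(\mu,e)$ of $\g\oplus E$. We write $\xi\cdot y$ for the vector field generated by $\xi\in\g$.

Let $\phi=X_1+iX_2\in\g_\C$. We work with complex differential forms on $\g_\C\times Y$, modulo the ideal generated by the components of $\dd\phi$. Expressions which are linear in $\xi\in\g$ are extended complex linearly to $\phi$ and $\bar\phi$, and real inner products are extended bilinearly. Let $\chi=(\chi_\g,\chi_E)$ be odd variables in the fibres of $\g\oplus E$, anticommuting with one-forms. Let $F(\xi)$ be the vertical part of the action of $\xi$ on $\g\oplus E$, minus the curvature $\nabla^2$. Set
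\begin{align}
\theta&:=\tfrac18([\bar\phi,\phi],\dd\bar\phi)+\tfrac12(\bar\phi\cdot y,\dd y),\nonumber\\
S&:=\tfrac12\big(|[X_1,X_2]|^2+|X_1\cdot y|^2+|X_2\cdot y|^2+|\sigma|^2\big),\label{action}\\
\Theta&:=\dd\theta+(\nabla\sigma,\chi)-\tfrac12(F(\phi)\chi,\chi).\nonumber
\end{align}
We write $\gamma(a):=(2\pi)^{-1/2}e^{-a^2/2}$.

\begin{Definition}\label{density}
For a polynomial $\Xi$ in the odd variables $\dd\bar\phi,\dd y,\chi$, let $\den{\Xi}$ be the form of top degree on $\g_\C\times Y$ obtained from $\Xi e^{-S+\Theta}$ by Berezin integration over $\chi$ and multiplication by $\dd\phi_1\wedge\dots\wedge\dd\phi_n$. We normalize this operation so that it sends $e^{-|\sigma|^2/2+(\nabla\sigma,\chi)}$ to
\begin{align}\label{normal}
\bigwedge_{a=1}^n\Big(\frac{i}{2\pi}\dd\phi_a\wedge\gamma(\mu_a)\dd\mu_a\Big)\wedge\bigwedge_{l}\gamma(e_l)(\nabla e)_l.
\end{align}
Components refer to an orthonormal basis of $\g$ and a real oriented orthonormal frame of $E$. Complex spaces carry their complex orientation.
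\end{Definition}

The normalization (\ref{normal}) is a product of even factors, one for each line in $\g$ and each complex line in $E$. It is therefore multiplicative under orthogonal decompositions, without signs.

\begin{Lemma}\label{ward}
Let the metric of $Y$ and the section $\sigma$ depend smoothly on a parameter $t$, and put $\Xi:=\partial_t\theta+(\partial_t\sigma,\chi)$. Then for $f\in C_c^\infty(\g_\C\times Y)$,
\begin{align*}
\frac{\dd}{\dd t}\int f\den{1}=-\int\den{\dd f\,\Xi}.
\end{align*}
\end{Lemma}

\begin{proof}
Let $\iota(\phi)$ be contraction with the vector field of $\phi$ on $\g_\C\times Y$. Since $\iota(\phi)\dd\phi=[\phi,\phi]=0$, the odd derivation $\mathcal D:=\nabla-\iota(\phi)-(\sigma,\partial_\chi)$ acts modulo $\dd\phi$. We have
\begin{align*}
-S+\Theta=\mathcal D\theta+\Big(-\tfrac12|\sigma|^2+(\nabla\sigma,\chi)-\tfrac12(F(\phi)\chi,\chi)\Big).
\end{align*}
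Invariance of $\theta$ gives $\mathcal D^2\theta=0$. The bracket is the exponent of the Mathai--Quillen form. It is annihilated by $\mathcal D$, because $(\nabla-\iota(\phi))\nabla\sigma=-F(\phi)\sigma$ and $(\nabla-\iota(\phi))F(\phi)=0$. Also $\partial_t(-S+\Theta)=\mathcal D\Xi$. Hence
\begin{align*}
\mathcal D\big(f\,\Xi\,e^{-S+\Theta}\big)=\dd f\,\Xi\,e^{-S+\Theta}+f\,\partial_te^{-S+\Theta}.
\end{align*}
On the left, the terms with $\iota(\phi)$ or $\partial_\chi$ have no top coefficient, and the term with $\nabla$ becomes an exact form of compact support. Stokes' theorem finishes the proof.
\end{proof}

We will use $f_R(X):=f(|X|/R)$, where $f$ is smooth, equal to $1$ on $[0,1]$ and equal to $0$ on $[2,\infty)$. On cells which meet its support all weights of Definition \ref{weights} are $\lesssim R^{3/2}$. Therefore
\begin{align}\label{cutoff}
\dd f_R\ \text{ has size }\lesssim R^{1/2}.
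\end{align}

The \emph{Yang--Mills datum} is $Y=\g\otimes K$ with the section $\sigma$ of Lemma \ref{algebra}. We write $y=(Z,\Phi)\in\g_\C\oplus\g_\C^q$ and $Z=X_3+iX_4$. The bundle $E$ is trivial, and its fibre is $\g_\C^q$ with the \emph{conjugate} complex structure. The first component of $\sigma$ is
\begin{align}\label{moment}
\mu(y)=-\sum_a[\operatorname{Re}y_a,\operatorname{Im}y_a],\qquad (\dd\mu(v),\xi)=(\xi\cdot y,iv).
\end{align}

\begin{Lemma}\label{ym}
For the Yang--Mills datum, and for an orientation of $\R^{2D-4}$ which depends only on $D$, we have $\int\den{1}=\vol(G)\cZ_D(\g)$.
\end{Lemma}

\begin{proof}
Lemma \ref{algebra} gives $S=c(X)^2/2$. With $\psi=\dd y$ and $\hat\chi=(-\frac12\dd\bar\phi,\chi)$, formula (\ref{action}) reads
\begin{align*}
\Theta=\tfrac12([\bar\phi,\psi],\psi)+\sum_j\big((\ad y_j\otimes L_{e_j})\psi,\hat\chi\big)-\tfrac12([\phi,\hat\chi],\hat\chi).
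\end{align*}
This is $\Theta_0$ for $\Psi=(\psi,\hat\chi)$. Since $\frac{i}{2\pi}\dd\phi_a\wedge\frac12\dd\bar\phi_a$ is $(2\pi)^{-1}$ times the area form, each basis vector of $\g$ contributes the same constant $\pm(2\pi)^{-1-(D-3)/2}$. We orient $\R^{2D-4}$ so that the sign is positive.
\end{proof}

From now on we use this orientation. The values found below are positive, so it is the one named in the introduction.

\section{Coupling to a flag manifold}\label{secflag}

In this section and the next, $D=4$. Fix a regular $\zeta\in\ft$, and let $\Delta^+$ be the set of roots which are positive on $\zeta$. The orbit $\cO:=G\zeta\subset\g$ has a standard invariant K\"ahler structure $(\mathsf g,\mathsf J)$, for which
\begin{align}\label{kaehler}
(v,\xi)=\mathsf g(\xi\cdot k,\mathsf Jv),\qquad k\in\cO,\ v\in T_k\cO,\ \xi\in\g.
\end{align}
The weights of $T$ on the complex vector space $T_\zeta\cO$ are the negative roots. We put $Z\cdot k:=X_3\cdot k+\mathsf J(X_4\cdot k)$.

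\begin{Definition}\label{flagdatum}
The \emph{flag datum} with parameters $\kappa,t$ is $Y=\g_\C\times\cO$ with the metric $|\dd Z|^2+\kappa^2\mathsf g$, the bundle $E=T\cO$ with the metric $\mathsf g$ and its Levi-Civita connection, and the section
\begin{align*}
\sigma(Z,k)=\big(-[X_3,X_4]+tk,\ \kappa\,Z\cdot k\big).
\end{align*}
We use it for $0\leq\kappa\leq1$, $t=0$, and for $\kappa=1$, $t\geq0$. In the second case we write $I_\g(\zeta,t):=\int\den{1}$. For $\g=0$ this integral is $1$.
\end{Definition}

\begin{Lemma}\label{flagbound}
Let $\kappa>0$. On $\{S\leq s\}$ we have $t\leq Cs$ and $c(X)\lesssim1$. The weights of Definition \ref{weights} extend to $\dd k$ and $\chi_E$, with values at most $\kappa^{-1/2}$, so that the following holds. If $\Xi$ is invariant and has size $\lesssim\lambda$, then the integral of $e^S|\den{\Xi}|$ over the part of $\{S\leq s\}$ above the cell of $x$ is $\lesssim\lambda\prod_jR_j^{-6}$.
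\end{Lemma}

\begin{proof}
By (\ref{kaehler}), $([X_3,X_4],k)=\mathsf g(X_3\cdot k,\mathsf JX_4\cdot k)\leq\frac12|Z\cdot k|^2$. For $\kappa=1$, pairing the first component of $\sigma$ with $k$ thus gives $t|\zeta|^2\leq Cs$. It follows that $c(X)\lesssim1$. By invariance we may now assume $X=x+u$ with $|M_xu|\lesssim1$.

The open Bruhat cell centred at a fixed point of $T$ is equivariantly biholomorphic to the tangent space at that point. By compactness, bounded polydiscs in these charts cover $\cO$. We work in one of them, with coordinates $k_\alpha$ in which $\xi\in\ft$ generates the field $(i\alpha(\xi)k_\alpha)_\alpha$. Put $p_\alpha:=\jp{\kappa\alpha(x)}$. The bounds on $\kappa|X_1\cdot k|$, $\kappa|X_2\cdot k|$, $\kappa|Z\cdot k|$ and $|u|$ give
\begin{align}\label{kbound}
|k_\alpha|\lesssim p_\alpha^{-1},\qquad \kappa|x_\mu\cdot k|\lesssim1,\quad \mu=1,\dots,4.
\end{align}
So $k$ lies in a set of volume $\lesssim\prod p_\alpha^{-2}$.

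Multiplying the coordinate frame by the inverse square root of its Gram matrix, we obtain a $T$-equivariant unitary frame. In this frame the covariant derivative of the field of $\xi\in\ft$ is $\operatorname{diag}(i\alpha(\xi))+O(|\xi\cdot k|)$. Let $A_{\beta\alpha}$ be the $\beta$-component of the $\alpha$-th coordinate vector. This smooth function has $T$-weight $\beta-\alpha$, so differentiation along $x_\mu\cdot k$ and (\ref{kbound}) give
\begin{align*}
|A_{\beta\alpha}|\lesssim\jp{\kappa(\alpha-\beta)(x)}^{-1}\lesssim(p_\beta/p_\alpha)^{1/2}.
\end{align*}
By (\ref{greedy}), $\alpha(h_j)\neq0$ implies $p_\alpha\geq\kappa R_j$. Hence
\begin{align}\label{hbound}
|(h_j\cdot k)_\beta|\lesssim\sum_{\alpha(h_j)\neq0}p_\alpha^{-3/2}p_\beta^{1/2}\lesssim(\kappa R_j)^{-3/2}p_\beta^{1/2}.
\end{align}

Give the $\beta$-components of $\dd k$ the weight $(\kappa p_\beta)^{-1/2}$, and those of $\chi_E$ the weight $(\kappa/p_\beta)^{1/2}$. There are three kinds of terms in $\Theta-\Theta_0$.
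\begin{enumerate}
\item The curvature term is quadratic in both $\dd k$ and $\chi_E$. It has size $\lesssim1$.
\item The terms of total degree two in $\dd k,\chi_E$ contain the covariant derivative of the field of some $X_\mu$. After rescaling, its $(\beta,\beta')$-entry carries the factor $\kappa(p_\beta p_{\beta'})^{-1/2}$. These terms have size $\lesssim1$ by (\ref{kbound}).
\item The remaining terms are $\frac12\kappa^2\mathsf g(\dd\bar\phi\cdot k,\dd k)$, $\kappa\,\mathsf g(\dd Z\cdot k,\chi_E)$ and $t(\dd k,\chi_\g)$. By (\ref{kaehler}), their rescaled coefficients are $\lesssim\kappa^{3/2}p_\beta^{-1/2}|(\xi\cdot k)_\beta|$ times the weight of the direction $\xi\in\g$. This is $\lesssim1$, trivially for a unit vector $\xi\in\g_\alpha$, and by (\ref{hbound}) for $\xi=h_j$.
\end{enumerate}
The product of the new weights is $\prod p_\alpha^{-2}$, which cancels against the volume available to $k$. The claim now follows as in Proposition \ref{power}.
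\end{proof}

Since $\int_{|a|\geq R}\jp{a}^{-6}\dd a\leq CR^{-2}$ in $\R^4$, summation over cells and (\ref{layers}) give, for $\Xi$ as in the Lemma,
\begin{align}\label{tail}
\int|\den{\Xi}|\leq C\lambda,\qquad\int_{|X|\geq R}|\den{\Xi}|\leq C\lambda R^{-2}.
\end{align}

\begin{Proposition}\label{ends}
For $\g\neq0$ we have $I_\g(\zeta,0)=|W|\vol(G)\cZ_4(\g)$, and $\lim_{t\to\infty}I_\g(\zeta,t)=0$.
\end{Proposition}

\begin{proof}
Only the levels $s\geq t/C$ occur in (\ref{layers}), which proves the second claim. Let $t=0$. For the parameter $\kappa$, the insertion of Lemma \ref{ward} is $\Xi=\kappa\,\mathsf g(\bar\phi\cdot k,\dd k)+\mathsf g(Z\cdot k,\chi_E)$, which has size $\lesssim\kappa^{-1/2}$. By (\ref{cutoff}) and (\ref{tail}), $\int\den{\dd f_R\,\Xi}=O(\kappa^{-1/2}R^{-3/2})$. So $\int\den{1}$ is constant for $\kappa\in(0,1]$. It is continuous at $\kappa=0$, because (\ref{tail}) is uniform in $\kappa$. At $\kappa=0$ the density is the product of the Yang--Mills density and the Euler form of $\cO$, and the latter has integral $|W|$.
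\end{proof}

\section{The boundary term at infinity}\label{secflux}

For the parameter $t$ the insertion is $\Xi=(k,\chi_\g)$, which has size $\lesssim R^{3/2}$ on the support of $f_R$. The estimates (\ref{cutoff}) and (\ref{tail}) then only show that the boundary term is bounded. We will compute its limit, and we begin with the two Gaussian models which appear after freezing.

In both models the Lie algebra is a line $\R h$ with $|h|=1$. The even variable along $h$ is $x=(\phi,Z)\in\C^2\setminus\{0\}$, the odd variables along $h$ are $\Psi_h=(\dd Z,-\frac12\dd\bar\phi,\chi_h)$, and $\nu$ is a non-zero real number.

\begin{Lemma}\label{line}
Let $h$ act by $i\nu$ on a variable $v\in\C$ and on $E=\C$, and let $e=i\nu Zv$. Take the terms of $-S+\Theta$ which involve $v,\dd v,\chi_E$, omitting $\mu$. The integral of their exponential over $v$ and $\chi_E$ is $1+\nu^{-1}\omega$, where
\begin{align*}
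\omega=\frac{2\bar\phi\,\dd\bar Z\wedge\dd Z+\dd\bar\phi\wedge(Z\dd\bar Z-\bar Z\dd Z)}{2i|x|^4},\qquad\int_{|x|=R}\dd\phi\wedge\omega=4\pi^2i\quad\text{for all }R>0.
\end{align*}
\end{Lemma}

\begin{proof}
The model depends on $x$ only through $\nu x$, so let $\nu=1$. The integral over $\chi_E$ leaves
\begin{align*}
\frac{e^{-|x|^2|v|^2/2}}{2\pi}\Big(\phi+\frac{1}{2i}\dd(\overline{Zv})\wedge\dd(Zv)\Big)\wedge\exp\Big(\frac{\bar\phi}{2i}\dd\bar v\wedge\dd v+\frac1{4i}\dd\bar\phi\wedge(\bar v\dd v-v\dd\bar v)\Big).
\end{align*}
The coefficient of the area form $\frac1{2i}\dd\bar v\wedge\dd v$ is $\frac1{2\pi}e^{-|x|^2|v|^2/2}\big(|x|^2+\frac12|v|^2|x|^4\omega\big)$, and its integral is $1+\omega$. The form $\dd\phi\wedge\omega$ is invariant under dilations, and $\dd(|x|^4\dd\phi\wedge\omega)$ is $8i$ times the volume form. The unit ball has volume $\pi^2/2$.
\end{proof}

\begin{Lemma}\label{plane}
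Let $J$ be the rotation of $\R^2$ by $\pi/2$, and let $\Psi$ be odd variables in $\R^2\otimes\R^4$. Then
\begin{align*}
\frac{\nu^2|x|^2}{(2\pi)^3}\int_{\R^2\otimes x^\perp}e^{-\frac12\nu^2|x|^2|u|^2}\int\exp\Big(\frac\nu2\big((J\otimes\Gamma(x))\Psi,\Psi\big)-\nu\sum_\mu(Ju_\mu\otimes\Gamma^\mu\Psi_h,\Psi)\Big)\dd\Psi\,\dd u
\end{align*}
equals $1$ plus a term of degree four in $\Psi_h$.
\end{Lemma}

\begin{proof}
We have $\Pf(\nu J\otimes\Gamma(x))=\nu^4\det\Gamma(x)=\nu^4|x|^4$, and the Gaussian in the six variables $u$ has integral $(2\pi)^3(\nu|x|)^{-6}$. This gives the constant term. Write $u=(u',u'')$ with $u',u''\in x^\perp$. As $J^{-1}$ is off-diagonal, the term of degree two in $\Psi_h$ is bilinear in $u'$ and $u''$, so its Gaussian integral vanishes.
\end{proof}

For a wall $H$, let $h$ be a unit normal and let $L\subset G$ be the centralizer of $h$. Its Lie algebra is $\fl=\R h\oplus\fl'$, where $\fl'$ is semisimple with Cartan subalgebra $H$. We write $\zeta=ah+\zeta'$ with $\zeta'\in H$. Then $\zeta'$ is regular in $\fl'$.

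\begin{Proposition}\label{flux}
For $t\geq0$,
\begin{align}\label{recursion}
\frac{\dd}{\dd t}I_\g(\zeta,t)=-2\pi\sum_{H\text{ wall}}\vol(G/L)\,a\,\gamma(ta)\Big(\sum_{\beta\in\Delta^+\setminus H}\frac1{\beta(h)}\Big)I_{\fl'}(\zeta',t).
\end{align}
\end{Proposition}

\begin{proof}
Put $\mathcal B_R:=-\int\den{\dd f_R\,(k,\chi_\g)}$. This is bounded uniformly in $R$ and $t$. By Lemma \ref{ward} and dominated convergence in $t$, it suffices to show that $\mathcal B_R$ tends to the right hand side of (\ref{recursion}). That side is continuous in $t$ by (\ref{tail}).

\emph{Step 1: Localization.} The cell of $x$ contributes $\lesssim R^2\prod_jR_j^{-6}$, and only cells with $R\lesssim R_r$ occur. If $r\geq2$, the cells with $R_{r-1}\geq\Lambda$ therefore contribute $O(\Lambda^{-2})$, uniformly in $R$. On the others, $x$ is within $O(\Lambda)$ of $h\otimes\R^4$, where $h$ is normal to the wall spanned by $\beta_1,\dots,\beta_{r-1}$. The levels above $s$ contribute an amount which tends to zero as $s\to\infty$, again uniformly in $R$. Up to an arbitrarily small error, we may thus restrict to the set where $S$ is bounded and $X$ is at bounded distance from one of the cones
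\begin{align*}
G\cdot\big(h\otimes(\R^4\setminus0)\big)\cong G\times_{N(L)}(\R^4\setminus0),
\end{align*}
where $N(L)$ is the normalizer of $L$. Cones of non-conjugate $L$ meet the unit sphere in disjoint compact manifolds.

\emph{Step 2: Coordinates.} In a tubular neighbourhood of such a cone, $X$ is conjugate to
\begin{align*}
R\,h\otimes x+X'+R^{-1}u,\qquad x\in\R^4\setminus0,\quad X'\in(\fl')^4,\quad u\in\fl^\perp\otimes x^\perp.
\end{align*}
On the set of Step 1, $|x|^{\pm1}$ and $X'$ are bounded, and so is $u$, by (\ref{lagrange}). Moreover $|h\cdot k|=O(R^{-1})$. The zero set $\cO\cap\fl$ of this Killing field is a finite union of $L$-orbits $\cO'$, each a totally geodesic K\"ahler submanifold. Hence $k=\exp_{k'}(R^{-1}v)$, with $k'$ in some $\cO'$ and a bounded normal vector $v$. Conversely, each compact set of parameters $(x,X',u,k',v)$ lies in a set of the kind used in Step 1. So it is enough to find the limit of the density on compact sets of parameters.

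Integration over the conjugates produces the Jacobian
\begin{align}\label{jac}
\vol(G/N(L))\prod_{\alpha\in\Delta^+\setminus H}\big(R\,\alpha(h)|x|\big)^2\,(1+o(1)).
\end{align}
The stabilizer in $G$ of a point of $\cO'$ is a maximal torus of $L$, so $N(L)/L$ permutes the orbits $\cO'$ freely. Moving a point of $\cO'$ to $\zeta$ identifies the conjugacy classes of pairs $(L,\cO')$ with the walls. We may therefore sum over walls, take $\cO'=L\zeta$, and replace $N(L)$ by $L$ in (\ref{jac}). Then $\cO'$ is the orbit of $\zeta'$ in $\fl'$, translated by $ah$. Its normal space is a sum of lines on which $h$ acts by $-i\beta(h)$, $\beta\in\Delta^+\setminus H$.

\emph{Step 3: Freezing.} Trivialize $T\cO$ by parallel transport along the normal geodesics. Rescale the odd variables along $h$ by $R^{3/2}$, and those along $\fl^\perp$ and along the normal space of $\cO'$ by $R^{-1/2}$. Let $A$ be the covariant derivative of the field of $h$ at $k'$. It vanishes on $T\cO'$ and gives the action of $h$ on the normal space. The second covariant derivative of a Killing field is the curvature applied to the field. So at $k$ the field equals $R^{-1}Av+O(R^{-3})$, and its derivative equals $A+O(R^{-2})$.

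Inserting this in (\ref{action}), we find that $-S+\Theta$ converges locally uniformly. Modulo terms containing $\chi_h$, the limit is the sum of
\begin{enumerate}
\item the exponent of the flag datum of $(\fl',\zeta')$ at $(X',k')$,
\item the constant $-\frac12t^2a^2$,
\item the exponent in Lemma \ref{line} with $\nu=-\beta(h)$, for each $\beta\in\Delta^+\setminus H$,
\item the exponent in Lemma \ref{plane} with $\nu=\alpha(h)$, for each $\alpha\in\Delta^+\setminus H$.
\end{enumerate}
Indeed, $\Psi_h$ enters only through $[X,h]=R^{-1}[u,h]$ and $h\cdot k$, and the large part $R\,h\otimes x$ enters only through $\ad h$, $h\cdot k$ and its derivative. Every other term which contains a rescaled odd variable is $O(R^{-1/2})$.

Furthermore $\dd f_R\,(k,\chi_\g)=R^2\big(a\,\dd f(|x|)\,\chi_h+o(1)\big)$, so the terms of the exponent containing $\chi_h$ do not contribute. The powers of $R$ cancel. They are $R^4R^{-6}R^2$ along $h$, $R^{-2}R^2$ for each normal line, and $R^2R^{-6}R^4$ for each root plane in $\fl^\perp$.

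\emph{Step 4: The flux.} The limit density is integrable, and the variables of $\fl'$ and $\cO'$ give the factor $I_{\fl'}(\zeta',t)$. Two of the four odd variables along $h$ are supplied by $\dd f\,\chi_h$, so we need the term of degree two in the product of the Gaussian models. By Lemmas \ref{line} and \ref{plane} this term is $-\omega\sum_\beta\beta(h)^{-1}$. By (\ref{normal}), the remaining integral along $h$, including the sign in $\mathcal B_R$, is
\begin{align*}
-\frac{i}{2\pi}a\gamma(ta)\int_{\C^2}\dd\phi\wedge\dd f\wedge\omega=-\frac{i}{2\pi}a\gamma(ta)\int_{|x|=1}\dd\phi\wedge\omega=2\pi a\gamma(ta).
\end{align*}
Multiplying the factors gives (\ref{recursion}).
\end{proof}

\subsection{The main result}

It remains to solve the recursion. Let $\gamma_\ft$ be the standard Gaussian measure on $\ft$, so that $\gamma_\ft(\cone B)$ is the normalized solid angle of $\cone B$. Let $|B|$ be the volume of the parallelepiped spanned by $B$.

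\begin{Theorem}\label{main}
For any $\xi\in\ft$ which lies on no wall,
\begin{align}\label{mainformula}
\cZ_4(\g)=\frac1{|W|}\sum_{B\subseteq\Delta^+\text{ basis}}\frac{\gamma_\ft(\cone B)}{[Q:\Z B]}=\frac1{|W|^2}\sum_{w\in W}\mathcal N(w\xi).
\end{align}
\end{Theorem}

\begin{proof}
We claim that
\begin{align}\label{solution}
I_\g(\zeta,t)=(2\pi)^r\vol(G/T)\sum_{B\subseteq\Delta^+\text{ basis}}\frac{\gamma_\ft(t\zeta+\cone B)}{|B|}.
\end{align}
For $r=0$ both sides are $1$. For $r>0$ both sides tend to zero as $t\to\infty$, the left by Proposition \ref{ends}, and the right because $(\cdot,\zeta)\geq t|\zeta|^2$ on $t\zeta+\cone B$.

The derivative of $\gamma_\ft(t\zeta+\cone B)$ is a sum over the facets of the cone. If $B=B'\cup\{\beta\}$ and $B'$ spans the wall $H$, the corresponding facet contributes
\begin{align*}
-\operatorname{sign}(\beta(h))\,a\,\gamma(ta)\,\gamma_H(t\zeta'+\cone B'),
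\end{align*}
and $|B|=|\beta(h)||B'|$. Now use (\ref{solution}) for $\fl'$, and $\vol(G/T)=\vol(G/L)\vol(L/T)$. It follows that the derivative of the right hand side of (\ref{solution}) is the right hand side of (\ref{recursion}). This proves (\ref{solution}) by induction on $r$.

Since $G$ is adjoint, $|B|\vol T=(2\pi)^r[Q:\Z B]$. Setting $t=0$ and applying Proposition \ref{ends} gives the first equality in (\ref{mainformula}).

The middle term of (\ref{mainformula}) is the $\gamma_\ft$-average over $\xi$ of the right hand term. It thus suffices to show that $\sum_w\mathcal N(w\xi)$ does not change across a wall. Up to a constant factor this sum is $\sum_P\sum_{B\subseteq P}|B|^{-1}\mathbf 1_{\cone B}(\xi)$, where $P$ runs through all positive systems. Let $\xi$ cross $H$ in the direction $h$, at a point $\xi'$ which lies on no other wall. The term of $P$ jumps by
\begin{align*}
\Big(\sum_{B'\subseteq P\cap H}\frac{\mathbf 1_{\cone B'}(\xi')}{|B'|}\Big)\Big(\sum_{\beta\in P\setminus H}\frac1{\beta(h)}\Big),
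\end{align*}
where $B'$ runs through bases of $H$. Let $w_P$ be the element of the Weyl group of $\fl'$ which maps $P\cap H$ to its negative. It fixes $h$. The involution $P\mapsto-w_PP$ preserves the first factor and changes the sign of the second, so the jumps cancel.
\end{proof}

\section{Reduction of the dimensions six and ten}\label{secmass}

Now let $q\in\{1,3\}$, and write $X=(A,\Phi)$ with $A=(X_1,\dots,X_4)$. For $m\geq0$ put
\begin{align*}
P_m(\Phi)_a:=[\Phi_{a+1},\Phi_{a+2}]-m\Phi_a,\qquad e_m:=[Z,\Phi]+\overline{P_m(\Phi)},
\end{align*}
where the bracket in $P_m$ is omitted if $q=1$. We replace the section $e=e_0$ of the Yang--Mills datum by $e_m$, and write $I(m):=\int\den{1}$. Invariance of the inner product and the Jacobi identity give
\begin{align}\label{orth}
[Z,\Phi]\perp\overline{P_m(\Phi)}\qquad\text{for all }Z\in\g_\C.
\end{align}
Together with Lemma \ref{algebra} this yields
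\begin{align}\label{massaction}
2S=c(A)^2+\sum_{\nu=1}^4|[A_\nu,\Phi]|^2+|\mu(\Phi)|^2+|P_m(\Phi)|^2,\qquad\Theta=\Theta_0-m(\dd\bar\Phi,\chi_E).
\end{align}

\begin{Lemma}\label{vacua}
\begin{enumerate}
\item We have $m|\Phi|\leq C(|\mu(\Phi)|+|P_m(\Phi)|+m^2)$.
\item The common zeros of $\mu$ and $P_1$ form finitely many $G$-orbits. For $q=1$ the only zero is $\rho=0$. For $q=3$ the zeros are the triples $\rho\in\g^3$ which define homomorphisms $\su(2)\to\g$. At a zero $\rho$, the common kernel of $\dd\mu$ and $\dd P_1$ is $\tau(\g)$, where $\tau\xi:=[\xi,\rho]$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Only $q=3$ needs an argument. By scaling let $m=1$, and put $\varepsilon:=|\mu(\Phi)|+|P_1(\Phi)|$. The six real components of $\Phi$ satisfy $c(\Phi)\leq\varepsilon+|\Phi|$. Write $\Phi=x+u$ as in Lemma \ref{near}. Pairing $P_1(\Phi)$ with $x$ gives
\begin{align*}
|x|^2\leq\varepsilon|x|+C\sum_\alpha|\alpha(x)||u^\alpha|^2\leq\varepsilon|\Phi|+C(\varepsilon+|\Phi|)^{3/2}.
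\end{align*}
As $|u|^2\leq C(\varepsilon+|\Phi|)$, we obtain $|\Phi|\leq C(1+\varepsilon)$.

The zeros of $P_1$ are the homomorphisms $\mathfrak{sl}_2(\C)\to\g_\C$. By conjugacy of maximal compact subgroups, each is $G_\C$-conjugate to a triple in $\g^3$, where $\mu$ vanishes. A $G_\C$-orbit meets $\mu^{-1}(0)$ in at most one $G$-orbit \cite{KN}, so we have found all common zeros. Whitehead's lemma $H^1(\mathfrak{sl}_2(\C),\g_\C)=0$ says that $\ker\dd P_1=\tau(\g_\C)$. By (\ref{moment}), $\dd\mu$ is injective on $i\tau(\g)$. This identifies the common kernel. The orbits of zeros are therefore isolated, and by the first part there are finitely many.
\end{proof}

\begin{Proposition}\label{massconst}
For all $m\geq0$ we have $I(m)=\vol(G)\cZ_D(\g)$.
\end{Proposition}

\begin{proof}
Suppose $m\lesssim1$. On $\{S\leq s\}$, Lemma \ref{vacua} gives $m|\Phi|\lesssim1$, and hence $c(X)\lesssim1$. In Definition \ref{weights} we lower the weight of the $4q$ variables $\dd\Phi,\chi_E$ along $h_j$ to $\min(R_j^{3/2},m^{-1/2})$. Then $\Theta$ has size $\lesssim1$. As in Proposition \ref{power}, the cell of $x$ contributes
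\begin{align*}
\lesssim\prod_jR_j^{-6}\big(R_j^{-6q}+m^{2q}\big)
\end{align*}
to the integral of $e^S|\den{1}|$. Write $\beta_j(x)=(a,a')\in\R^4\oplus\R^{2q}$. Only cells with $m|a'|\lesssim1$ occur, and the integral of $\jp{a'}^{-6q}+m^{2q}$ over this range is $\lesssim1$. For fixed $a'$, the integral of $\jp{(a,a')}^{-6}$ over $\{a:|(a,a')|\geq R\}$ is at most $C\jp{R}^{-2}$. Therefore
\begin{align}\label{masstail}
\int_{\{S\leq s,\ |X|\geq R\}}e^S|\den{1}|\lesssim\jp{R}^{-2},\qquad R\geq0,
\end{align}
and an invariant insertion multiplies this bound by its size.

It follows that $I$ is continuous on $[0,\infty)$. The insertion $-(\bar\Phi,\chi_E)$ of Lemma \ref{ward} has size $\lesssim1$, locally uniformly in $m>0$. By (\ref{cutoff}) the boundary term is $O(R^{-3/2})$, so $I$ is constant. Its value at $0$ is given by Lemma \ref{ym}.
\end{proof}

\begin{Theorem}\label{main2}
We have $\cZ_6(\g)=\cZ_4(\g)$, and $\cZ_{10}(\g)$ is given by (\ref{ten}).
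\end{Theorem}

\begin{proof}
We compute the limit of $I(m)$ as $m\to\infty$. For the levels $s\geq m^{1/2}$ we have $m\lesssim1$, so their contribution tends to zero by (\ref{masstail}) and (\ref{layers}). Assume from now on that $S\leq s\leq m^{1/2}$ and that $m$ is large.

\emph{Step 1: Localization.} By Lemma \ref{vacua}, after conjugation $\Phi=m\rho+w$, where $\rho$ is one of finitely many zeros, $w\perp\tau(\g)$ and $|w|\leq Cs/m$. Let $\fc=\fc_\rho=\ker\tau$, and write $A=A'+A''$ with $A'\in\fc^4$ and $A''\in(\fc^\perp)^4$. Since $\fc$ preserves $\tau(\g)^\perp$, the component of $[A_\nu,\Phi]$ in $\tau(\g)$ is $m\tau A''_\nu+O(|A''||w|)$. Thus
\begin{align}\label{slice}
m|w|+m|A''|+c(A')\lesssim1.
\end{align}

\emph{Step 2: Uniform integrability.} Let $\fa$ be a Cartan subalgebra of $\fc$. By (\ref{slice}) and Lemma \ref{near}, a conjugate of $X$ is at distance $\lesssim1$ from $\fa^4\times\{m\rho\}$. For this step only, choose the conjugate $(x+u,m\rho+w)$, $x\in\fa^4$, which minimizes the distance. Then $\sum_\nu[x_\nu,u_\nu]+m\tau^*w=0$.

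The expressions squared in (\ref{massaction}) vanish at $(x,m\rho)$, and their quadratic parts do not depend on $m$. So their linearizations at this point, applied to $(u,w)$, are $\lesssim1$. Add the squares of these linearizations to $|\sum_\nu[x_\nu,u_\nu]+m\tau^*w|^2$. The mixed terms in $u$ and $w$ cancel, because $\ad x_\nu$ is skew and commutes with $\tau$. With (\ref{lagrange}) we obtain
\begin{align}\label{coercive}
\sum_\nu\big(|[x_\nu,u]|^2+|[x_\nu,w]|^2\big)+m^2\big(|\tau u|^2+|\tau^*w|^2+|\dd\mu(w)|^2+|\dd P_1(w)|^2\big)\lesssim1,
\end{align}
where the differentials are taken at $\rho$.

Decompose $\fc$ and $\fc^\perp$ into real weight spaces of $\fa$. On the space of weight $\pm\beta$, let $M$ be $\jp{\beta(x)}$ in $\fc$, and $\jp{\beta(x)}+m$ in $\fc^\perp$. Put $M':=M+m$. By Lemma \ref{vacua}, (\ref{coercive}) implies $|Mu|+|M'w|\lesssim1$. This remains true if $x$ is moved to a nearest point of a fixed lattice in $\fa^4$. We also have
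\begin{gather*}
|M[\xi,\eta]|\leq C|M\xi||M\eta|,\qquad|M'[\xi,\eta]|\leq C|M\xi||M'\eta|,\\
|M[\xi,x]|+|M'[\xi,m\rho]|\leq C|M^2\xi|.
\end{gather*}
So the proof of Lemma \ref{volume} applies with $\exp\fa$ in place of $T$. It shows that the conjugates of these tuples, for fixed $x$, fill a volume $\lesssim(\det M)^{-2}(\det M')^{-2q}$.

The weights of $\fa$ on $\g$ span $\fa^*$, since $\g$ has no centre. As in Definition \ref{weights}, choose weight spaces with independent weights $\beta_j$ and successively minimal eigenvalues $R_j$ of $M$, and let $(h_j)$ be the dual basis. Rescale $\dd\bar\phi,\dd Z,\chi_\g$ by $R_j^{3/2}$ along $h_j$ and by $M^{-1/2}$ on $\fa^\perp$. Rescale $\dd\Phi,\chi_E$ by $M'^{-1/2}$. Then $\Theta$ has size $\lesssim1$. The terms from $x,u,w$ are estimated as in Proposition \ref{power}. The terms from $m\rho$ vanish on $\fc$ and preserve the weight spaces in $\fc^\perp$, where $m\leq M$. For the mass term we use $m\leq M'$.

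The lattice point $x$ therefore contributes $\lesssim\prod_jR_j^{-6}$. Hence the region $|A|\geq R$ contributes $O(R^{-2})$, uniformly in $m$. If $\fc$ has a non-zero centre, its roots do not span $\fa^*$, so one of the chosen weight spaces lies in $\fc^\perp$. The whole contribution of $\rho$ is then $O(m^{-2})$.

\emph{Step 3: The limit.} Let $\fc$ be semisimple or zero, and put $l:=\dim\fc^\perp$. We return to the coordinates of Step 1. By Step 2 and (\ref{slice}) it suffices to take the limit for $A'$, $mA''$ and $mw$ in compact sets. Integration over the conjugates gives the Jacobian
\begin{align*}
\frac{\vol G}{\vol C_\rho}\,m^l\det(\tau^*\tau|_{\fc^\perp})^{1/2}(1+o(1)).
\end{align*}
Rescale all odd variables by $m^{-1/2}$, except for the $\fc$-components of $\dd\bar\phi,\dd Z,\chi_\g$. The total power of $m$ is $l-4l-(2qn-l)+(2l+2qn)=0$. The exponent converges to the sum of the four-dimensional Yang--Mills exponent of $\fc$ at $A'$ and the exponent of the remaining variables, linearized at $(A,\Phi)=(0,\rho)$ with $m=1$. The first summand gives the factor $\vol(\operatorname{Int}\fc)\cZ_4(\fc)$, where $\operatorname{Int}\fc$ is the adjoint group of $\fc$.

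The second summand splits into blocks. Choose an orthonormal eigenbasis of $\tau^*\tau$ on $\fc^\perp$, and let $\xi$ be one of its vectors, with eigenvalue $\lambda$. On the line $\C\tau\xi$ use the positively oriented coordinates $(p,\vartheta)\mapsto(\vartheta-ip)\tau\xi$. Here $\vartheta$ is the group parameter along the orbit, and the $\xi$-component of $\mu$ is $\lambda p$ by (\ref{moment}). Together with the $\xi$-component of $\phi$, this line gives the form
\begin{align*}
\frac i{2\pi}\dd\phi\wedge\gamma(\lambda p)\lambda\dd p\wedge\frac\lambda2\dd\bar\phi\wedge\dd\vartheta\;e^{-\lambda|\phi|^2/2}.
\end{align*}
Its integral over $\phi$ and $p$ is $-\dd\vartheta$. The use of the parameter $\vartheta$ absorbs the determinant in the Jacobian, so this block contributes $-1$. The $\xi$-component of $Z$ is mapped complex linearly onto $\C\tau\xi\subset E$. As $E$ has the conjugate orientation, it contributes a second factor $-1$. Finally, by (\ref{orth}) and $\ker\dd P_1=\tau(\g_\C)$, the map $\overline{\dd P_1}$ is an antilinear automorphism of $\tau(\g_\C)^\perp$. As a map into $E$ it preserves orientation, and it contributes $+1$.

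Altogether,
\begin{align*}
\cZ_D(\g)=\lim_{m\to\infty}\frac{I(m)}{\vol G}=\sum_\rho\frac{\vol(\operatorname{Int}\fc_\rho)}{\vol C_\rho}\,\cZ_4(\fc_\rho),
\end{align*}
where the sum is over the orbits of zeros with $\fc_\rho$ semisimple or zero. For $q=1$ only $\rho=0$ occurs. For $q=3$ this is (\ref{ten}), because $\operatorname{Int}\fc_\rho$ is the quotient of $C_\rho^0$ by its centre.
\end{proof}

\section{Applications}

We first deduce the formulas conjectured for the unitary groups.

\begin{Corollary}\label{sun}
For all $N\geq2$ we have $\cZ_4(\su(N))=\cZ_6(\su(N))=N^{-2}$, and $\cZ_{10}(\su(N))=\sum_{k\mid N}k^{-2}$.
\end{Corollary}

\begin{proof}
The positive roots are $e_i-e_j$, $i<j$. The bases among them are the spanning trees on $\{1,\dots,N\}$, and each generates $Q$. The vector $\xi=(1,\dots,1,1-N)$ lies on no wall, as no non-empty proper subset of its entries has sum zero. A permutation $w\xi$ can lie in a cone of positive roots only if its partial sums are non-negative. This forces $w\xi=\xi$, which holds for $(N-1)!$ elements $w$.

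Root a tree at the vertex $N$. In the expansion of $\xi$ in the vectors $e_i-e_{\operatorname{parent}(i)}$, the $i$-th coefficient is the number of vertices of the subtree at $i$, which is positive. So $\xi$ lies in the cone of the tree exactly when $\operatorname{parent}(i)>i$ for all $i<N$. There are $(N-1)!$ such trees. Theorem \ref{main} gives $\cZ_4=((N-1)!/N!)^2=N^{-2}$.

A homomorphism $\rho$ is an $N$-dimensional representation of $\su(2)$. If its multiplicities are $k_1,k_2,\dots$, then $C_\rho=\big(\prod U(k_j)\big)/U(1)$. The Lie algebra of this group is semisimple or zero exactly when $\rho$ consists of $k$ copies of one irreducible representation. Then $k\mid N$, and $C_\rho=PU(k)$ is connected with trivial centre. Theorem \ref{main2} completes the proof.
\end{proof}

For the inner product $(\xi,\eta)=-2\operatorname{tr}(\xi\eta)$ and the measure $(2\pi)^{-Dn/2}\dd X$, which are the conventions of \cite{KNS}, the unnormalized IKKT integral is thus
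\begin{align*}
\frac{2^{N(N+1)/2}\,\pi^{(N-1)/2}}{2\sqrt N\,\prod_{j=1}^{N-1}j!}\sum_{k\mid N}\frac1{k^2}.
\end{align*}

We finish with the other simple Lie algebras of rank two.

\begin{Example}
In rank two, $\gamma_\ft(\cone B)$ is the angle between the two roots divided by $2\pi$. Ordering the pairs of positive roots by their angle, we get
\begin{align*}
\cZ_4(\mathfrak{so}(5))&=\tfrac18\Big(3\cdot\tfrac18+\big(1+\tfrac12\big)\tfrac14+\tfrac38\Big)=\tfrac9{64},\\
\cZ_4(\g_2)&=\tfrac1{12}\Big(5\cdot\tfrac1{12}+\big(2+\tfrac23\big)\tfrac16+\tfrac32\cdot\tfrac14+\big(1+\tfrac13\big)\tfrac13+\tfrac5{12}\Big)=\tfrac{151}{864}.
\end{align*}
The centralizers which occur in (\ref{ten}) are $1$, $SU(2)$, $SO(5)$ for $\mathfrak{so}(5)$, and $1$, $S_3$, $SU(2)$, $SU(2)$, $G_2$ for $\g_2$. Hence
\begin{align*}
\cZ_{10}(\mathfrak{so}(5))=1+\tfrac18+\tfrac9{64}=\tfrac{81}{64},\qquad\cZ_{10}(\g_2)=1+\tfrac16+\tfrac18+\tfrac18+\tfrac{151}{864}=\tfrac{1375}{864}.
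\end{align*}
These are the numbers obtained from the contour prescription in \cite{KS,St}.
\end{Example}

\end{document}
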